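\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
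\DeclareMathOperator{\av}{av}

\keywords{weighted complete intersections, K-stability, automorphism groups}
\subjclass[2020]{14J45, 14J50, 14M10, 32Q20}
\title{K-stability of weighted complete intersections of small index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a numerical criterion for the K-stability of quasismooth complex Fano weighted complete intersections, valid in every dimension and codimension. In particular, such a variety of index one is K-stable whenever its smallest degree is not a sum of two weights. First, we extend an optimal degeneration of a complete intersection to the ambient space. We next use derivations of the limit to prove the criterion. Finally, we prove a version in which the ambient space is an arbitrary klt Fano variety.
\end{abstract}
\maketitle

\section{Introduction}

Many properties of a quasismooth hypersurface in weighted projective space can be read off from the weights and the degree. For instance, Esser \cite[Theorem 3.1]{Esser} determined when its linear automorphism group is finite. Apart from linear cones, his criterion says that this happens exactly when the degree is not a sum of two of the weights. For Fano varieties there is a much stronger property, K-stability, which implies both that the automorphism group is finite \cite{BX} and that a K\"ahler--Einstein metric exists \cite{LXZ}. In this paper, we show that Esser's condition implies K-stability when the index is small, for complete intersections of any codimension.

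Let $X \subset \PP(a_0,\ldots,a_{n+c})$ be a well-formed quasismooth complete intersection of dimension $n$, with weights $a_0 \leq \cdots \leq a_{n+c}$ and equations of degrees $d_1 \leq \cdots \leq d_c$ that have no linear terms. It is Fano when its {\it index} $I = \sum a_i - \sum d_l$ is positive. The search for K\"ahler--Einstein metrics in index one goes back to Johnson and Koll\'ar \cite{JK}. It has been completed, family by family, for hypersurfaces of dimension two \cite{CPS} and recently for terminal threefolds \cite{CO,Okada,Morita}. The results known in higher dimensions place strong restrictions on the weights or concern only general members.

In Section \ref{extension}, we suppose that $X$ is not K-stable and extend an optimal degeneration of $X$ to the ambient space in a minimal way (Theorem \ref{extend}). Vector fields on the ambient space specialize to locally nilpotent derivations of the limit. Minimality forces one of the resulting normal vector fields to have a pole, and we show that such a pole is very constrained (Proposition \ref{pole}).

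Section \ref{weighted} contains the main result: if $d_1$ is not a sum of two weights and
$$I \left( \frac{1}{a_0} + \cdots + \frac{1}{a_{c-1}} \right) \leq \frac{n+1}{2},$$
then $X$ is K-stable (Theorem \ref{main}). There is no assumption of generality, of divisibility, or on the singularities. In index one, the inequality follows from the condition on $d_1$ (Corollary \ref{indexone}). We don't settle the case where $d_1$ is a sum of two weights. There we prove, under the same inequality, that K-stability can be tested along one explicit coordinate section of $X$.

Finally, in Section \ref{general}, we replace weighted projective space by an arbitrary klt Fano variety $Y$, which may be K-unstable. The same conclusions hold under a bound on the index that involves only the dimensions, the index of $Y$ and the stability threshold of $Y$ (Theorem \ref{ambient}).

\subsection{Background on Cones and Valuations} \label{background}

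All varieties are complex, and Fano varieties are klt. A {\it Fano cone of index $\iota$} is a section ring $S = \bigoplus_{m} H^0(Y,mH)$, where $Y$ is Fano and $H$ is an ample $\Q$-Cartier Weil divisor with $-K_Y \sim \iota H$. Such a ring is klt and Gorenstein, and its canonical module is generated in degree $\iota$. The basic example is the graded polynomial ring of a well-formed weighted projective space, with $\iota = \sum a_i$.

More generally, let $W$ be a normal Gorenstein graded domain of dimension $N$, finitely generated over $W_0 = \C$, with $W_m \neq 0$ for large $m$. Let $\omega$ be a homogeneous generator of its canonical module. By a {\it valuation} on $W$ we mean a quasi-monomial (equivalently, Abhyankar) valuation $\nu$ of $\Frac W$, trivial on $\C$ and invariant under the grading torus. We don't require that $\nu \geq 0$ on $W$. Set
\begin{align*}
A(\nu) &= \max_{g_i \in \Frac W} \nu\left( \frac{\omega}{\dlog g_1 \wedge \cdots \wedge \dlog g_N} \right), \\
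\av(\nu) &= \lim_{m \to \infty} \frac{N}{m \dim W_m} \max_{\{p_i\}} \sum_i \nu(p_i),
\end{align*}
where the $g_i$ are algebraically independent and $\{p_i\}$ runs over the bases of $W_m$.

The first maximum is attained by local coordinates $z_i$ in which $\nu$ is monomial, because the operators $z_i \partial/\partial z_i$ don't decrease $\nu$ (compare \cite{Temkin}). Thus $A(\nu)$ is the log discrepancy on $\Spec W$ when $\nu \geq 0$. The second maximum is attained by any basis compatible with $\nu$; see \cite{BJ} for the existence of the limit. We'll use the fact that any two filtrations of $W_m$ have a common compatible basis \cite[Lemma 3.1]{AZ}. Since $\dim W_m$ is asymptotic to a multiple of $m^{N-1}$, for every positive integer $b$ we have
\begin{equation} \label{count}
\sum_{k \geq 1} \dim W_{m-kb} \sim \frac{m \dim W_m}{Nb}.
\end{equation}
Filtering by the powers of a nonzero element $x \in W_b$ therefore gives
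\begin{equation} \label{lower}
\av(\nu) \geq \nu(x)/b \quad \text{if } \nu \geq 0 \text{ on } W.
\end{equation}

Our rings will often have a second grading, by {\it weight}. In that case we only consider valuations invariant under both tori. Adding $t \wt$ to the values of $\nu$ on bihomogeneous elements gives a valuation $\nu + t \wt$ for each real $t$. Both $A$ and $\av$ are additive under this operation, and $A(\wt)$ is the weight of $\omega$. The same holds for $\nu + t \deg$, with $A(\deg) = \deg \omega$ and $\av(\deg) = N$.

If $W$ is the Fano cone of $(Y,H)$, valuations on $Y$ correspond to those $\nu \geq 0$ on $W$ that take the value zero on some homogeneous element of positive degree. The {\it stability threshold} $\delta(Y)$ is the largest number such that
\begin{equation} \label{delta}
A(\nu) \geq \frac{\delta(Y)\, \iota}{N} \av(\nu)
\end{equation}
for all of these. It is also the limit of the least log canonical thresholds of the anticanonical divisors of basis type \cite{BJ}. The variety $Y$ is K-semistable if and only if $\delta(Y) \geq 1$, and K-stable if and only if $\delta(Y) > 1$ (see \cite{LXZ}). Our main external input is the existence of optimal degenerations.

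\begin{theorem}[{\cite{BLZ}, \cite[Theorem 1.2]{LXZ}}] \label{optimal}
Let $X$ be a Fano variety with $\delta(X) \leq 1$. Then $\delta(X)$ is computed by a prime divisor over $X$. This divisor induces a special test configuration $\mathcal{X}$, whose central fiber is a Fano variety $X_0$ with $\delta(X_0) = \delta(X)$.
\end{theorem}

Let $R$ be the Fano cone of $(X,H)$, of index $I$, and let $u \geq 0$ be the valuation on $R$ given by this divisor, scaled to have integer values. Then $\bar{R} = \gr_u R$ is a Fano cone of index $I$ over $X_0$. Indeed, the closure $\mathcal{H}$ of $H \times \mathbb{G}_{\mathrm{m}}$ satisfies $-K_{\mathcal{X}} \sim I\mathcal{H}$, so its section ring is klt and Gorenstein. The ring $\bar{R}$ is the quotient of this ring by the parameter of the base, so it is Gorenstein. Since $\mathcal{X}$ is smooth at the codimension one points of $X_0$, the variety $\Spec \bar{R}$ is a $\mathbb{G}_{\mathrm{m}}$-bundle over $X_0$ outside codimension two. Hence $\bar{R}$ is normal and is the section ring of $\mathcal{H}|_{X_0}$.

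We'll need two computations with $A$ and $\av$.

\begin{lemma} \label{rees}
Let $v \geq 0$ be a homogeneous $\Q$-valued valuation of $W$ such that $\gr_v W$ is finitely generated, normal and Gorenstein. Then $v$ is quasi-monomial, and $A(v)$ and $\av(v)$ agree with $A(\wt)$ and $\av(\wt)$ on $\gr_v W$.
\end{lemma}

\begin{proof}
The claim about $\av$ is immediate. After scaling, $v$ has integer values. Its extended Rees algebra in $W[t,t^{-1}]$ is normal and Gorenstein, with $t$ of weight $-1$. The order of vanishing along $\{t = 0\}$ is the Gauss extension of $v$ with $v(t) = 1$. Thus $v$ is Abhyankar, and $\omega \wedge dt$ vanishes to order $A(v)$ along this divisor. The residue of $t^{-A(v)} \omega \wedge \dlog t$ therefore generates the canonical module of $\gr_v W$, and it has weight $A(v)$.
\end{proof}

Now let $\partial_1,\ldots,\partial_j$ be commuting homogeneous locally nilpotent derivations of $W$, or of its localization at a homogeneous element. Assume that they are linearly independent over $\Frac W$. Write $\deg_\partial p$ for the largest $|\alpha|$ with $\partial^\alpha p \neq 0$, and put
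$$D(\partial_1,\ldots,\partial_j) = -\av(-\deg_\partial).$$
This is the normalized average of $\deg_\partial$ over a compatible basis. If $\partial'$ is a linear combination of the $\partial_i$ whose coefficients are killed by all the $\partial_i$, then $D(\partial') \leq D(\partial_1,\ldots,\partial_j)$.

\begin{lemma} \label{flow}
In this situation, the following hold.
\begin{enumerate}
\item For a valuation $\nu_0$ and a real number $e$, the formula $\nu(p) = \min_\alpha (\nu_0(\partial^\alpha p) + e|\alpha|)$ defines a valuation. For all nonzero $h_1,\ldots,h_j \in \Frac W$,
$$A(\nu) \leq A(\nu_0) + je + \nu_0\big(\det(\partial_i h_k/h_k)\big).$$
In particular, $-\deg_\partial$ is a valuation with $A(-\deg_\partial) \leq -j$.
\item If each $\partial_i$ preserves $W$ and has degree $-b_i < 0$, then $D(\partial_1,\ldots,\partial_j) \leq \sum 1/b_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
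(1) Let $K = \Frac W$, and let $\tilde{\nu}$ be the Gauss extension of $\nu_0$ to $K(t_1,\ldots,t_j)$ with $\tilde{\nu}(t_i) = e$. With respect to $\Omega = \omega \wedge dt_1 \wedge \cdots \wedge dt_j$, we have $A(\tilde{\nu}) = A(\nu_0) + je$. The automorphism $\varphi = \exp(\sum t_i \partial_i)$ multiplies $\Omega$ by a unit of a polynomial ring in the $t_i$. This unit equals $1$ at $t = 0$, so $\varphi$ preserves $\Omega$. We have $\nu = \tilde{\nu} \circ \varphi|_K$, so $\nu$ is an Abhyankar valuation. For algebraically independent $g_1,\ldots,g_N \in K$, the chain rule gives
$$\frac{\Omega}{\bigwedge_i \dlog \varphi(g_i) \wedge \bigwedge_k \dlog h_k} = \pm\, \varphi\left( \frac{\omega}{\bigwedge_i \dlog g_i} \right) \cdot \det(\partial_i h_k/h_k)^{-1}$$
whenever the determinant is nonzero. The left side has value at most $A(\tilde{\nu})$, which proves the inequality. For the last claim, take $\nu_0$ trivial and $e = -1$.

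(2) Order the multi-indices first by $|\alpha|$ and then lexicographically. Let $\alpha(p)$ be the largest $\alpha$ with $\partial^\alpha p \neq 0$, so that $\deg_\partial p = |\alpha(p)|$. Choose a basis of $W_m$ compatible with the filtration by $\alpha(p)$. The operator $\partial_i^k$ is injective on the span of the basis elements with $\alpha_i \geq k$, so there are at most $\dim W_{m-kb_i}$ of them. Sum over $i$ and $k$ and apply \eqref{count}.
\end{proof}

\section{Extension of Degenerations} \label{extension}

Let $S$ be the Fano cone of $(Y,H)$, of index $\iota$ and dimension $N = n+c+1$, where $n \geq 2$ and $c \geq 1$. Let $f_1,\ldots,f_c \in S$ be homogeneous of degrees $0 < d_1 \leq \cdots \leq d_c$, and put $R = S/(f_1,\ldots,f_c)$ and $X = \Proj R$. We assume that $X$ is a {\it quasismooth} complete intersection, meaning that $\Spec R$ is smooth of dimension $n+1$ outside the vertex. We also assume that it is {\it well-formed}, meaning that $\mathbb{G}_{\mathrm{m}}$ acts freely in codimension one on $\Spec R$, and that $I = \iota - \sum d_l$ is positive. Then $R$ is a Fano cone of index $I$ over $X$. Well-formed quasismooth Fano weighted complete intersections in the sense of \cite{IF} are of this kind.

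Throughout this section, we suppose that $X$ is not K-stable. Fix $u$ and $\bar{R} = \gr_u R$ as after Theorem \ref{optimal}, and put
$$\gamma = \frac{\delta(X)\, I}{n+1}, \qquad \text{so that} \qquad A(u) = \gamma \av(u), \quad 0 < \gamma \leq \frac{I}{n+1}.$$
We assume that $\gamma < d_1$, which will hold in both applications.

It is easy to extend $u$ to $S$ by giving the $f_l$ a very large weight. The limit is then a polynomial ring over $\bar{R}$, and it says nothing about the embedding. We instead make this weight as small as possible.

\begin{theorem} \label{extend}
There are a rational number $\lambda \geq 0$ and a valuation $v \geq 0$ on $S$ with $v(f_l) = \lambda$ for all $l$, such that $V = \gr_v S$ is a finitely generated normal Gorenstein domain with the following properties. Here $s_l \in V$ is the initial form of $f_l$, and $B \subset V$ is the subring of weight zero.
\begin{enumerate}
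\item The $s_l$ form a regular sequence, and $V/(s_1,\ldots,s_c) = \bar{R}$.
\item If $\lambda > 0$, then $V$ is not a polynomial ring in $s_1,\ldots,s_c$ over a bigraded subring.
\item For a valuation $\nu$ on $V$, put
$$\Psi(\nu) = A(\nu) - \gamma \av(\nu) - \sum_{l=1}^c \left(1 - \frac{\gamma}{d_l}\right) \nu(s_l).$$
Then $\Psi(\wt) = 0$, and $\Psi(\nu) \geq 0$ whenever $\nu \geq 0$ on $B$. The inequality is strict if $\delta(X) < 1$ and $\nu > 0$ on the irrelevant ideal $B_+$.
\end{enumerate}
\end{theorem}

\begin{remark}
The coefficients $1 - \gamma/d_l$ are modeled on the cone construction of Li and Liu \cite{LL}. The proof of (3) uses the idea, due to Abban and Zhuang \cite{AZ}, of combining compatible bases with inversion of adjunction. It is important below that $\nu$ need not have a center on $\Spec V$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{extend}]
We construct $v$ in Step 1 and prove (2) and (3) in Steps 2 and 3.

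\smallskip
\noindent{\bf Step 1}: Fix bihomogeneous generators $\bar{g}_1,\ldots,\bar{g}_k$ of $\bar{R}$ of positive degree, and finitely many bihomogeneous generators $\rho_j \in \C[y_1,\ldots,y_k]$ of their ideal of relations. A {\it lift} of $\bar{g}_i$ is a homogeneous $g_i \in S$ whose image in $R$ has initial form $\bar{g}_i$. A choice of lifts gives a graded surjection
$$\pi: \C[y_1,\ldots,y_k,z_1,\ldots,z_c] \rightarrow S, \qquad y_i \mapsto g_i, \quad z_l \mapsto f_l.$$
Give $y_i$ the weight of $\bar{g}_i$, and give each $z_l$ weight $\lambda$. Call $\lambda \geq 0$ {\it admissible} if, for some choice of lifts, each $\rho_j$ can be completed to an element $\rho_j + \rho_j' + \rho_j''$ of $\ker \pi$, homogeneous for the degree, such that:
\begin{itemize}
\item $\rho_j' \in \C[y]$, and all its monomials have weight greater than $\wt \rho_j$;
\item $\rho_j'' \in (z_1,\ldots,z_c)$, and all its monomials have weight at least $\wt \rho_j$.
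\end{itemize}
Since the $\bar{g}_i$ generate $\bar{R}$, we can always choose $\rho_j'$ so that $\rho_j + \rho_j'$ vanishes in $R$. Hence every large $\lambda$ is admissible. A monomial $y^\alpha z^\beta$ of $\rho_j''$ imposes the condition $\lambda \geq (\wt \rho_j - \wt y^\alpha)/|\beta|$. The numerator is an integer and $|\beta| \leq \deg \rho_j$, so these bounds lie in a discrete subset of $\Q$ that is independent of the lifts and of $\rho_j',\rho_j''$. Therefore there is a least admissible $\lambda$, and it is rational. Fix it, along with suitable lifts.

Give $S$ the image of the weight filtration under $\pi$. Let $V$ be the associated graded ring and $s_l$ the class of $f_l$ in weight $\lambda$. By admissibility, $V/(s)$ is a quotient of $\bar{R}$, so there is a surjection $\bar{R}[z] \rightarrow \gr_{(s)} V$. Both sides have the Hilbert series of $S$, because the $f_l$ form a regular sequence. The surjection is thus an isomorphism, which proves (1). As $\bar{R}$ is a normal Gorenstein domain, so is the positively graded ring $V$. In particular, the filtration comes from a valuation $v$, to which Lemma \ref{rees} applies.

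\smallskip
\noindent{\bf Step 2}: Suppose that $V = V'[s_1,\ldots,s_c]$ is a polynomial ring over a bigraded subring $V'$. Then $V'$ maps isomorphically to $\bar{R}$. Choose homogeneous $g_i' \in S$ whose initial forms are the elements of $V'$ corresponding to the $\bar{g}_i$. These are new lifts, and $v(\rho_j(g')) > \wt \rho_j$. The initial forms of the $g_i'$ and the $f_l$ generate $V$. Hence $\rho_j(g')$ is a polynomial in the $g_i'$ and $f_l$ all of whose monomials have weight strictly greater than $\wt \rho_j$. These strict inequalities survive a small decrease of $\lambda$. By minimality, $\lambda = 0$.

\smallskip
\noindent{\bf Step 3}: Write $\beta \cdot d = \sum \beta_l d_l$ and $q_l(m) = \sum_\beta \beta_l \dim \bar{R}_{m - \beta \cdot d}$. Since $V$ and $\bar{R}[s]$ have the same bigraded Hilbert series, \eqref{count} gives
\begin{equation} \label{asymp}
q_l(m) \sim \frac{m \dim V_m}{N d_l}, \qquad \sum_\beta (m - \beta \cdot d) \dim \bar{R}_{m - \beta \cdot d} \sim \frac{(n+1)\, m \dim V_m}{N}.
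\end{equation}
It follows that $\av(\wt) = \av(u) + \sum \lambda/d_l$ on $V$. By adjunction and Lemma \ref{rees}, $A(\wt) = A(u) + c\lambda$. Thus $\Psi(\wt) = 0$. Similarly, $\Psi(\deg) = I - (n+1)\gamma = (1-\delta(X))I$.

Next, there are numbers $e_m^0 \sim m \dim \bar{R}_m/((n+1)\gamma)$ such that $(\Spec \bar{R}, \dv(G)/e_m^0)$ is log canonical whenever $G$ is the product of a basis of $\bar{R}_m$. Indeed, the cone over a log canonical pair $(X_0,\Delta)$ with $\Delta \sim_{\Q} -tK_{X_0}$ and $t \leq 1$ is log canonical. For sufficiently divisible $m$, the claim thus follows from $\delta(X_0) = \delta(X) \leq 1$. For other $m$, multiply the basis by an element of bounded degree and complete the result to a basis in a divisible degree. Set $e_m = \sum_\beta e^0_{m - \beta \cdot d}$. By \eqref{asymp},
$$e_m \sim \frac{m \dim V_m}{N \gamma}, \qquad \frac{q_l(m)}{e_m} \rightarrow \frac{\gamma}{d_l} < 1.$$

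Suppose first that $\nu \geq 0$ on all of $V$, and fix a large $m$. Choose positive integers $\theta_l$ such that the numbers $\beta \cdot \theta$ with $\beta \cdot d \leq m$ are distinct. Filter $V$ by the ideals $(s^\beta : \beta \cdot \theta \geq i)$; by (1), the associated graded ring is $\bar{R}[s]$. Let $G$ be the product of a basis of $V_m$ compatible with both this filtration and $\nu$. Its initial form is $G_0 \prod s_l^{q_l(m)}$, where $G_0$ is a product of bases of the spaces $\bar{R}_{m - \beta \cdot d}$. The Rees algebra of the filtration degenerates the pair
$$\left( \Spec V,\ \sum_l \left(1 - \frac{q_l(m)}{e_m}\right) \dv(s_l) + \frac{1}{e_m} \dv(G) \right)$$
to $(\Spec \bar{R}[s], \sum \dv(s_l) + \dv(G_0)/e_m)$. The latter pair is log canonical by convexity. By inversion of adjunction \cite{Kawakita}, the former is log canonical near the vertex, and hence everywhere. Evaluating on $\nu$ and letting $m \to \infty$ gives $\Psi(\nu) \geq 0$.

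If we only know that $\nu \geq 0$ on $B$, then for large $t$ the valuation $\nu + t\wt$ is nonnegative on a set of bihomogeneous generators of $V$. Hence $\Psi(\nu) = \Psi(\nu + t \wt) \geq 0$. If $\nu > 0$ on $B_+$, this applies to $\nu - \epsilon \deg$ for small $\epsilon > 0$, and we get $\Psi(\nu) \geq \epsilon (1-\delta(X)) I$.
\end{proof}

We now bring in the vector fields on $\Spec S$. Let $\tau$ be the largest value of $v(p) - v(\xi p)$ for $0 \neq p \in S$ and $\xi \in \Der(S)$. It exists because the values of $v$ are discrete and the difference is at most the largest weight of a generator of $V$. Each $\xi$ induces a derivation $\bar{\xi}$ of $V$ of weight $-\tau$, and some $\bar{\xi}$ is nonzero. If $\tau > 0$, the $\bar{\xi}$ are locally nilpotent and kill $B$, as $V$ has no negative weights. They also commute, because $[\xi,\xi']$ lowers $v$ by at most $\tau < 2\tau$. We call $\bar{\xi}$ {\it tangent} if it is nonzero, is bihomogeneous and kills every $s_l$. If $\tau > \lambda$, every nonzero bihomogeneous $\bar{\xi}$ is tangent.

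Let $\mathfrak{a} \subset S$ be the annihilator of the cokernel of the map $\Der(S) \rightarrow S^{\oplus c}$, $\xi \mapsto (\xi f_l)_l$. By quasismoothness, this homogeneous ideal has no zeros on $X$. For homogeneous $M \in \mathfrak{a}$, choose homogeneous derivations $\xi_{M,l}$ with
\begin{equation} \label{cramer}
\xi_{M,l}(f_l) = M, \qquad \xi_{M,l}(f_i) = 0 \quad (i \neq l).
\end{equation}
Write $\bar{p}$ for the image of $p \in S$ in $B = S/\{v > 0\}$. If $\lambda > 0$, then $\Proj B$ is the center $Z \subset X$ of $u$. In that case the elements $\bar{M}$ have no common zero on $Z$, and \eqref{cramer} shows that $\tau \geq \lambda$.

\begin{definition}
The {\it quadratic locus} $\Gamma \subset X$ is the set of common zeros on $X$ of all homogeneous elements of $S$ of positive degree less than $d_1/2$. We write $\Gamma' \subset \Gamma$ for the set of common zeros of those of positive degree at most $d_1/2$.
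\end{definition}

\begin{proposition} \label{pole}
Suppose that $\tau > 0$.
\begin{enumerate}
\item Every tangent derivation satisfies $\gamma D(\bar{\xi}) \geq 1$.
\item Suppose that $\gamma D(\bar{\xi}) \leq 1/2$ for every nonzero bihomogeneous $\bar{\xi}$. Then the center of $u$ is contained in $\Gamma$. If $\delta(X) < 1$, it is contained in $\Gamma'$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\bar{\xi}$ is tangent, the valuation $\nu = -\deg_{\bar{\xi}}$ is zero on $B$ and on the $s_l$. Theorem \ref{extend}(3) and Lemma \ref{flow}(1) give $0 \leq \Psi(\nu) \leq -1 + \gamma D(\bar{\xi})$. This proves (1).

Under the hypothesis of (2) there are no tangent derivations, so $\tau = \lambda > 0$. For $\bar{M} \neq 0$, consider the rational vector fields
$$\partial_l = \bar{\xi}_{M,l}/\bar{M}, \qquad l = 1,\ldots,c.$$
They don't depend on $M$: the derivation $M' \xi_{M,l} - M \xi_{M',l}$ kills every $f_i$, so it induces zero on $V$. They commute, kill $B$, are locally nilpotent on $V[1/\bar{M}]$ and satisfy $\gamma D(\partial_l) \leq 1/2$. Moreover, $(\partial_l s_i)$ is the identity matrix. If they all preserved $V$, Taylor expansion would make $V$ a polynomial ring in the $s_l$ over their common kernel, contrary to Theorem \ref{extend}(2). Since $V$ is normal, some $\partial = \partial_l$ therefore has a pole along a prime divisor of $\Spec V$.

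Let $E$ be any prime divisor along which $\partial$ has a pole; it is invariant under both tori. Each $\bar{M} \partial$ is regular, so each $\bar{M}$ vanishes on $E$. As these have no common zero on $Z$, we get $\ord_E > 0$ on $B_+$. Let $\sigma$ be the largest value of $\ord_E(h) - \ord_E(\partial h)$ for $0 \neq h \in \Frac V$. It is a positive integer, at least equal to the order of the pole. We test Theorem \ref{extend}(3) on the valuation
$$\nu(p) = \min_{k \geq 0} \ord_E(\partial^k p).$$
It agrees with $\ord_E$ on $B$ and is nonnegative on the $s_i$. By Lemma \ref{flow}(1), $A(\nu) \leq 1 - \sigma$. We also have $\nu(p) \geq \ord_E(p) - \sigma \deg_\partial p$. Using bases compatible with both $\ord_E$ and $\deg_\partial$, we get $\av(\nu) \geq \av(\ord_E) - \sigma D(\partial)$. Therefore
\begin{equation} \label{trade}
0 \leq \Psi(\nu) \leq 1 - \gamma \av(\ord_E) - \sigma \big(1 - \gamma D(\partial)\big),
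\end{equation}
and the first inequality is strict if $\delta(X) < 1$. Since $\av(\ord_E) > 0$ and $\gamma D(\partial) \leq 1/2$, this forces $\sigma = 1$. Thus all poles of $\partial$ are simple, and \eqref{trade} becomes $\av(\ord_E) \leq D(\partial)$.

Now let $x \in S$ be homogeneous of degree $b$, where $0 < b < d_l$, and suppose that $x$ doesn't vanish on $Z$. Then $\bar{x} \in B_+$ is nonzero and vanishes along every pole of $\partial$. Hence $\bar{x} \partial$ is a derivation of $V$, of degree $b - d_l$. By \eqref{lower} and Lemma \ref{flow}(2),
$$\frac{1}{b} \leq \av(\ord_E) \leq D(\partial) = D(\bar{x} \partial) \leq \frac{1}{d_l - b}.$$
So $b \geq d_l/2 \geq d_1/2$, and $b > d_1/2$ if $\delta(X) < 1$. This proves (2).
\end{proof}

\section{K-Stability in Weighted Projective Space} \label{weighted}

In this section, $X \subset \PP(a_0,\ldots,a_{n+c})$ is a well-formed quasismooth complete intersection of dimension $n \geq 2$ and index $I > 0$. The weights and degrees are in increasing order, and no equation has a linear term. The quadratic locus $\Gamma$ is cut out in $X$ by the variables of weight less than $d_1/2$.

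By \eqref{lower} and \eqref{delta}, $X$ can only be K-semistable if $I \leq (n+1)a_0$. This is the Lichnerowicz obstruction of \cite{GMSY}. The following theorem is a converse up to a factor of at most $2c$.

\begin{theorem} \label{main}
Suppose that
\begin{equation} \label{criterion}
I \left( \frac{1}{a_0} + \cdots + \frac{1}{a_{c-1}} \right) \leq \frac{n+1}{2}.
\end{equation}
\begin{enumerate}
\item Either $X$ is K-stable, or $\delta(X)$ is computed by a divisor whose center lies in $\Gamma$.
\item If $d_1 \neq a_i + a_j$ for all $i \neq j$, then $\Gamma$ is empty and $X$ is K-stable.
\item If the variables of weight at most $d_1/2$ have no common zero on $X$, then $X$ is K-semistable.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item For weighted hypersurfaces, Sano and Tasin \cite{ST} proved a lower bound for $\delta(X)$ when some weight greater than $1$ divides the degree. Campo, Fujita, Sano and Tasin \cite{CFST} proved K-stability in index one when at most two weights exceed $1$. In codimension two, the $85$ families of terminal threefolds of index one were completed by Okada \cite{Okada} and Morita \cite{Morita}. These works use the method of flags from \cite{AZ}.
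\item When all weights are $1$, the inequality \eqref{criterion} reads $n + 1 \geq 2cI$. Compare the ranges $n \geq I^3$ for smooth hypersurfaces of index $I \geq 3$ \cite{AZ2} and $n \geq 10c$ for smooth complete intersections of index one \cite{Zhuang}. General complete intersections in ordinary projective space are treated in \cite{CDG}.
\end{enumerate}
\end{remark}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X$ is not K-stable. We apply Section \ref{extension} to $S = \C[x_0,\ldots,x_{n+c}]$. By \eqref{criterion},
\begin{equation} \label{half}
\gamma \sum_{i=0}^{c-1} \frac{1}{a_i} \leq \frac{1}{2},
\end{equation}
and in particular $\gamma < d_1$. Some nonzero polynomial has positive value under $v$, and one of its iterated partial derivatives is a nonzero constant. Hence $\tau > 0$.

Let $\eta_i$ be the derivation of $V$ induced by $\partial/\partial x_i$. It has degree $-a_i$, and every $\bar{\xi}$ is a linear combination of the $\eta_i$ with coefficients in $B$. If $\tau > \lambda$, some $\eta_i$ is tangent. Proposition \ref{pole}(1) and Lemma \ref{flow}(2) then give $1 \leq \gamma/a_i$, contrary to \eqref{half}. So $\tau = \lambda$, and $\eta_i s_l \in B$ for all $i$ and $l$.

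Suppose that $c+1$ of the $\eta_i$ are linearly independent over $\Frac V$, and let $\nu = -\deg_\eta$ be the valuation they define. It is zero on $B$, and $\nu(s_l) \geq -1$. By Lemma \ref{flow} and \eqref{half},
$$\Psi(\nu) \leq -(c+1) + \gamma \sum_{i=0}^{c} \frac{1}{a_i} + \sum_{l=1}^c \left(1 - \frac{\gamma}{d_l}\right) < -1 + 2\gamma \sum_{i=0}^{c-1} \frac{1}{a_i} \leq 0.$$
This contradicts Theorem \ref{extend}(3). By \eqref{cramer}, the $\eta_i$ therefore span a space of dimension exactly $c$, and an element of this space is determined by its values on the $s_l$. Choose a basis $\eta_{i_1},\ldots,\eta_{i_c}$. All values $\bar{\xi} s_l$ lie in $B$, so each $\bar{\xi}$ is a combination of this basis with coefficients in $\Frac B$. By Lemma \ref{flow}(2) and \eqref{half},
$$\gamma D(\bar{\xi}) \leq \gamma D(\eta_{i_1},\ldots,\eta_{i_c}) \leq \frac{1}{2}$$
for every nonzero bihomogeneous $\bar{\xi}$. Proposition \ref{pole}(2) now gives (1) and (3).

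For (2), suppose that $p \in \Gamma$. Some $\partial f_1/\partial x_j$ is nonzero at $p$, so $f_1$ contains a monomial $x^\alpha x_j$ with $x^\alpha(p) \neq 0$. The monomial $x^\alpha$ is nonconstant, has degree less than $d_1$, and involves only variables of weight at least $d_1/2$. Hence it is a single variable $x_i$, and $d_1 = a_i + a_j$. By the hypothesis, $i = j$, and $x_i$ is the only variable of weight $d_1/2$. But then $x_i^2$ is the only monomial of $f_1$ that is nonzero at $p$, contradicting $f_1(p) = 0$.
\end{proof}

In index one, no bound on the codimension is needed.

\begin{corollary} \label{indexone}
Suppose that $X$ has index one and that $\Gamma$ is empty, as is the case when $d_1 \neq a_i + a_j$ for all $i \neq j$. Then $X$ is K-stable. In particular, it has a K\"ahler--Einstein metric and a finite automorphism group.
\end{corollary}

\begin{proof}
We verify \eqref{criterion}. The coordinate subspace with coordinates $x_n,\ldots,x_{n+c}$ has dimension $c$, so it meets $X$. Since $\Gamma$ is empty, $a_n < d_1/2$. We also have $a_{n+l} \leq d_l/2$ for $1 \leq l \leq c$. Otherwise $f_1,\ldots,f_l$, which have no linear terms, would vanish on the subspace with coordinates $x_{n+l},\ldots,x_{n+c}$. The other $c-l$ equations would have a common zero there, and it would lie in $\Gamma$.

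Put $a = a_n$. We've shown that the integers $d_l - a_{n+l}$ are greater than $a$. Since $I > 0$, it follows that $a_0 + \cdots + a_n > c(a+1)$. In particular $c \leq n$, and
$$(n+1)a > c(a+1) + \sum_{i=0}^{c-1}(a - a_i) = \sum_{i=0}^{c-1} (2a + 1 - a_i) \geq \sum_{i=0}^{c-1} \frac{2a}{a_i}.$$
The last step uses $(a_i - 1)(2a - a_i) \geq 0$. Dividing by $2a$ gives \eqref{criterion}.
\end{proof}

\begin{example}[Index one]
A hypersurface of degree $a_i + a_j$ with $i \neq j$ has index at least $n$. The case $c = 1$ of Corollary \ref{indexone} therefore covers all hypersurfaces of index one, including the families $X_{2n+3} \subset \PP(1^{n-1},2,2,n+1)$ left open in \cite{CFST}.

For examples of arbitrary codimension, take even degrees $d_l \geq 6$ in $\PP(1^p,2^q)$, where $p \geq 3$, $q \geq c+2$ and $p + 2q = 1 + \sum d_l$. The general member is quasismooth and well-formed, with non-isolated singularities. By the corollary, every quasismooth member is K-stable.
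\end{example}

The next example shows that $n+1$ cannot be replaced by $n+3$ in \eqref{criterion}. The instability comes from a generalized Eckardt point, as in \cite{CFST}.

\begin{example}
Let $a \geq 4$, $n = 2a+3$ and $d = 2a+1$. The hypersurface
$$X = \{y^2 x_0 + x_0^d + \cdots + x_n^d = 0\} \subset \PP(1^{n+1},a)$$
is well-formed and quasismooth of index $I = a + 3 = (n+3)/2$, and $d$ is not a sum of two weights. Give $y$ the value $0$, $x_0$ the value $d$, and the other variables the value $1$. This defines a valuation whose associated graded ring is the normal hypersurface $y^2 x_0 + x_1^d + \cdots + x_n^d = 0$. By Lemma \ref{rees}, it has $A = n$ and $\av = n + d - 1$. Hence
$$\delta(X) \leq \frac{n(n+1)}{I(n+d-1)} = \frac{4a^2 + 14a + 12}{4a^2 + 15a + 9} < 1.$$
\end{example}

Our argument gives no contradiction when the center of $u$ lies in $\Gamma$. If $s_1 = xy + g$, the vector field $x^{-1} \partial/\partial y$ has a simple pole along $\{x = 0\}$, and this is compatible with \eqref{trade} when $x$ has larger degree than $y$. The following question therefore remains open. The answer is yes for terminal threefolds \cite{Morita}.

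\begin{question}
Does Corollary \ref{indexone} hold when $\Gamma$ is nonempty?
\end{question}

\section{K-Stability in an Arbitrary Fano Variety} \label{general}

The proof of Theorem \ref{main} used the derivations $\partial/\partial x_i$, and most Fano cones have no derivations of negative degree. At the cost of a weaker constant, the stability threshold of the ambient variety can take their place.

\begin{theorem} \label{ambient}
Let $Y$ be a klt Fano variety with $-K_Y \sim \iota H$ for a Weil divisor $H$. Let $X \subset Y$ be a well-formed quasismooth complete intersection of divisors in $|d_1 H|,\ldots,|d_c H|$, where $d_1 \leq \cdots \leq d_c$, of dimension $n \geq 2$. Suppose that $I = \iota - \sum d_l$ satisfies
$$0 < \frac{I}{n+1} \leq \frac{1}{2c+1} \cdot \frac{\delta(Y)\, \iota}{n+c+1}.$$
Then either $X$ is K-stable, or $\delta(X)$ is computed by a divisor whose center lies in $\Gamma$. In particular, $X$ is K-stable if the linear systems $|mH|$ with $0 < m < d_1/2$ have no common base point on $X$. It is K-semistable if the same holds for $0 < m \leq d_1/2$.
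\end{theorem}

\begin{proof}
Suppose that $X$ is not K-stable, and put $\kappa = \delta(Y)\iota/N$, so that $\kappa \geq (2c+1)\gamma$. Applying \eqref{lower} and \eqref{delta} to a component of $\dv(f_1)$ gives $\kappa \leq d_1$. Thus $\gamma < d_1$, and Section \ref{extension} applies.

By Theorem \ref{extend}(1), $v$ is nontrivial and takes the value zero on some element of positive degree. So \eqref{delta}, Lemma \ref{rees} and the equality $\Psi(\wt) = 0$ give
$$\kappa \av(v) \leq A(v) \leq \gamma \av(v) + c\lambda.$$
Hence $\tau \geq \lambda \geq 2\gamma \av(v) > 0$. A nonzero bihomogeneous $\bar{\xi}$ lowers weights by $\tau$, so $\deg_{\bar{\xi}} p \leq \wt(p)/\tau$ for every nonzero bihomogeneous $p \in V$. Therefore
$$\gamma D(\bar{\xi}) \leq \frac{\gamma \av(v)}{\tau} \leq \frac{1}{2},$$
and the theorem follows from Proposition \ref{pole}(2).
\end{proof}

\begin{example}
Let $Y$ be a Fano variety of dimension at least $3$ with $-K_Y \sim \iota H$, where $H$ is Cartier and base point free. Let $X \in |dH|$ be any smooth divisor with $3 \leq d < \iota$. Theorem \ref{ambient} shows that $X$ is K-stable as soon as
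$$\frac{d}{\iota} \geq 1 - \frac{\delta(Y)}{4}.$$
Here $Y$ may be singular and K-unstable. When $Y$ is toric, $\delta(Y)$ can be read off from its polytope \cite{BJ}, so the numerical hypothesis of Theorem \ref{ambient} is again combinatorial.
\end{example}

\end{document}
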